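# Rigidity and smoothability of curve singularities in small embedding dimension

Claude

*Autonomous unpublished manuscript*

## Introduction

### Context

Let $R$ be the local ring of a reduced curve singularity. Its first-order deformations form a finite-dimensional vector space $T^1_R$, and obstructions lie in a second space $T^2_R$. The ring $R$ is *rigid* if $T^1_R=0$. It is *smoothable* if it has a deformation with smooth general fibre.

A long-standing conjecture [GLS, Conjecture II.1.11] asserts that singular reduced curves and singular normal surfaces are never rigid. Chen, Hu, Wu and Yau recently proved it for surfaces [CHWY]. For curves it is open. Over $\mathbb C$, the following results are known, among others.

- Every curve singularity in $\mathbb C^3$ is smoothable, hence not rigid, by Schaps [Sc]. The same holds for Gorenstein curve singularities in $\mathbb C^4$, by Waldi [Wa].
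- Singular monomial curves are not rigid, by Buchweitz [Bu].
- Non-smoothable curves exist, by Mumford [Mu] and Pinkham [Pi], and they already occur in $\mathbb C^4$ (see [Gr1, St]). Stevens [St] found non-smoothable Gorenstein curves. His cones over general self-associated point sets have embedding dimension at least $10$.
- For Gorenstein curves, the conjecture is equivalent to Berger's conjecture on the torsion of differentials. Gao [Ga] has disproved Berger's conjecture, but his curves are not Gorenstein.

We refer to [Gr2] for a survey. The theorems of Schaps and Waldi rest on the structure of free resolutions in codimension two, and in the Gorenstein case in codimension three. This leads to the

**Question.** *What happens one dimension higher? Can a singular curve in $\mathbb C^4$ be rigid? Is every Gorenstein curve in $\mathbb C^5$ smoothable?*

### Results

We answer both parts of this question, over an algebraically closed field $k$ of any characteristic. Let $\delta$, $m$ and $r$ be the delta invariant, the multiplicity and the number of branches of $R$. Let $e(R)$ be its Deligne number, whose definition is recalled in Section 1.3.

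**Theorem A** *[Theorem 3.1].* *Let $R$ be a reduced curve singularity of embedding dimension at most $4$. Then*
$$\dim T^1_R=e(R)+\tfrac12\dim T^2_R .$$
*In particular $\dim T^1_R\ge \delta+m-r$. Hence no singular reduced curve of embedding dimension at most $4$ is rigid.*

Deligne [De] showed that every smoothing component has dimension $e(R)$. The inequality $\dim T^1_R\geq e(R)$ was therefore known for smoothable curves. Theorem A removes that hypothesis in $4$-space and computes the difference.

**Theorem B** *[Theorem 4.1].* *There is a non-smoothable reduced Gorenstein curve singularity of embedding dimension $5$. It has $105$ smooth branches and $\delta=420$.*

By Waldi's theorem, $5$ is thus the smallest embedding dimension of a non-smoothable Gorenstein curve singularity over $\mathbb C$.

To prove Theorem A, we project the curve to a line and view it as a one-parameter family of commuting matrices. Its deformations are then governed by a self-dual Koszul complex over $k[[t]]$. Proposition 2.4 gives linear relations between the lengths attached to this complex, in any embedding dimension. With three matrices, these relations determine $\dim T^1_R$.

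Koszul complexes were used by Herzog [He] to prove cases of Berger's conjecture in small embedding dimension, and Herzog and Waldi [HW] studied lengths of cotangent modules of curves. For functions on space curves, the Milnor and Tjurina numbers agree by a theorem of Mond and van Straten [MvS], which Corollary 3.4 extends. The factor $\frac12$ is analogous to the halving of obstruction spaces on Calabi–Yau fourfolds [BJ], although we do not use that theory.

Theorem B uses Mumford's method of counting moduli [Mu]. We apply it to curves whose tangent cones have the symmetric Hilbert function of a compressed Gorenstein algebra. Iarrobino [Ia] used such algebras to find non-smoothable zero-dimensional schemes.

We do not settle the rigidity conjecture in embedding dimension $5$ or more. The remaining problems are listed at the end.

## 1. Generalities

### 1.1 Notation

A *curve singularity* is a reduced one-dimensional ring $R=S/I$, where $S=k[[z_1,\dots,z_n]]$. A complex analytic germ is replaced by its completion, which changes neither $T^1$ nor $T^2$. We write:

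- $\widetilde R=\prod_{j=1}^r k[[s_j]]$ for the normalization, and $K$ for the total ring of fractions;
- $\delta=\dim\widetilde R/R$;
- $\mathfrak c=\prod_j s_j^{c_j}k[[s_j]]$ for the conductor, and $c=\sum_j c_j$;
- $m_j$ for the multiplicity of the $j$-th branch, so that $m=\sum_j m_j$.

One has $c\le2\delta$, with equality if and only if $R$ is Gorenstein [Se1, IV.11].

If two lattices $A,A'$ contain a common sublattice $A''$ of finite codimension, we set
$$[A:A']=\dim A/A''-\dim A'/A''.$$
This index does not depend on $A''$, and it is additive.

### 1.2 The cotangent modules

Choose an exact sequence $0\to \mathcal R\to F\to I\to0$ with $F$ finite free over $S$. Let $\mathcal R_0\subset\mathcal R$ be the submodule generated by the Koszul relations. Following [LS],
$$T^1_R=\operatorname{coker}\big(R^n\to\operatorname{Hom}_S(I,R)\big),\qquad T^2_R=\operatorname{coker}\big(\operatorname{Hom}_S(F,R)\to\operatorname{Hom}_S(\mathcal R/\mathcal R_0,R)\big).$$
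The first map sends $(u_i)$ to $\sum u_i\,\partial/\partial z_i$. Both modules are independent of the presentation. They have finite length because the singularity is isolated.

**Lemma 1.1.** *The module $\operatorname{Ext}^1_S(R,R)=\operatorname{Hom}_S(I,R)$ is torsion-free. The torsion submodule of $\operatorname{Ext}^2_S(R,R)$ is $T^2_R$.*

*Proof.* The first assertion follows from $0\to I\to S\to R\to0$. The same sequence gives
$$\operatorname{Ext}^2_S(R,R)=\operatorname{Ext}^1_S(I,R)=\operatorname{coker}\big(\operatorname{Hom}_S(F,R)\to\operatorname{Hom}_S(\mathcal R,R)\big).$$
Hence there is an exact sequence
$$0\to T^2_R\to\operatorname{Ext}^2_S(R,R)\to\operatorname{Hom}_S(\mathcal R_0,R).$$
Its first term has finite length and its last term is torsion-free. ∎

### 1.3 The Deligne number

Let $\Theta=\operatorname{Der}_k(R)$ and $\widetilde\Theta=\bigoplus_j k[[s_j]]\,\frac{d}{ds_j}$. Both are lattices in $\bigoplus_j k((s_j))\,\frac d{ds_j}$. The *Deligne number* of $R$ is
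$$e(R)=3\delta-[\widetilde\Theta:\Theta].$$

The following bound is standard (see [Gr1]). We recall its proof.

**Lemma 1.2.** *One has $e(R)\ge 3\delta-c+m-r\ge\delta+m-r$.*

*Proof.* For $f\in R$, the derivative $df/ds_j$ has order at least $m_j-1$. So every element of the lattice
$$\bigoplus_j s_j^{\,c_j-m_j+1}k[[s_j]]\,\frac d{ds_j}$$
maps $R$ into $\mathfrak c\subset R$, and hence belongs to $\Theta$. This gives $[\widetilde\Theta:\Theta]\le c-m+r$. The second inequality follows from $c\le 2\delta$. ∎

## 2. Reduction to commuting matrices

In this section the embedding dimension is arbitrary.

### 2.1 Projection to a line

An element $t$ of the maximal ideal of $R$ is a *projection* if $dt/ds_j\ne0$ for every $j$.

A general linear combination of $z_1,\dots,z_n$ is a projection. Indeed, on each branch some $z_i$ has nonzero derivative. Otherwise the ring of that branch would lie in $k$, or in $k[[s_j^p]]$ with $p=\operatorname{char}k$, whereas its fraction field is $k((s_j))$.

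Fix a projection $t$ and a presentation
$$R=S/I,\qquad S=k[[t,x_1,\dots,x_q]].$$
Put $P=k[[t]]$ and $L=k((t))$. Then $R$ is a finite free $P$-module, generated as a $P$-algebra by the images $\bar x_i$ of the $x_i$. The algebra $K=R\otimes_PL$ is étale over $L$.

For a $P$-lattice $A\subset K$, let $A^\sharp$ be its dual for the form $\operatorname{Tr}_{K/L}(uv)$. We define
$$\Delta=[R^\sharp:R],\qquad T^1_t=\operatorname{coker}\Big(R^q\to\operatorname{Hom}_S(I,R),\quad (u_i)\mapsto\sum_{i=1}^q u_i\frac{\partial}{\partial x_i}\Big).$$
Thus $\Delta$ is the order of the discriminant of $R$ over $P$, and $T^1_t$ describes the deformations of the curve together with its map to the line.

**Proposition 2.1.** *One has $\dim T^1_R-e(R)=\dim T^1_t-\Delta$.*

*Proof.* The module $T^1_R$ is the quotient of $T^1_t$ by $R\cdot\partial/\partial t$. The class of $u\,\partial/\partial t$ vanishes in $T^1_t$ exactly when $u=D(t)$ for some $D\in\Theta$. Hence
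$$\dim T^1_t=\dim T^1_R+[R:\Theta(t)].\tag{1}$$

Put $\widetilde\Delta=[\widetilde R^\sharp:\widetilde R]$. The different of $k[[s_j]]$ over $P$ is generated by $dt/ds_j$ [Se2, III.7]. So $\widetilde\Delta=[\widetilde R:\widetilde\Theta(t)]$. Evaluation at $t$ is injective on derivations, and therefore
$$[R:\Theta(t)]=[R:\widetilde R]+[\widetilde R:\widetilde\Theta(t)]+[\widetilde\Theta(t):\Theta(t)]=-\delta+\widetilde\Delta+[\widetilde\Theta:\Theta].$$

By duality $[R^\sharp:\widetilde R^\sharp]=\delta$, so $\Delta=2\delta+\widetilde\Delta$. It follows that $\Delta-[R:\Theta(t)]=e(R)$. We conclude with (1). ∎

### 2.2 The Koszul complex

Let $E=\operatorname{End}_P(R)$. We identify $R$ with the subalgebra of multiplication operators in $E$. The operators
$$a_i:E\to E,\qquad a_i(\varphi)=\bar x_i\varphi-\varphi\bar x_i,$$
commute with each other. Their Koszul complex is
$$C^p=\textstyle\bigwedge^p(P^q)\otimes_P E,\qquad d(\alpha\otimes\varphi)=\sum_i(\varepsilon_i\wedge\alpha)\otimes a_i(\varphi),$$
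where $\varepsilon_1,\dots,\varepsilon_q$ is the standard basis of $P^q$. Write $H^p$ for its cohomology.

Since each $a_i$ vanishes on $R$, the modules $D^p=\bigwedge^p(P^q)\otimes_P R$ form a subcomplex with zero differential. We obtain maps
$$\iota_p:D^p\to H^p .$$

**Lemma 2.2.** *There are isomorphisms of $P$-modules $H^p\cong\operatorname{Ext}^p_S(R,R)$. The map $\iota_0$ is an isomorphism, and $\operatorname{coker}\iota_1\cong T^1_t$.*

*Proof.* The ring $\mathcal S=S\otimes_PR=R[[x_1,\dots,x_q]]$ is a finite free $S$-module. The elements $y_i=x_i-\bar x_i$ form a regular sequence in $\mathcal S$, with quotient $R$. Their Koszul complex is therefore a free resolution of the $S$-module $R$.

We have $\operatorname{Hom}_S(\mathcal S,R)=E$, and $y_i$ acts on this module as $a_i$. Applying $\operatorname{Hom}_S(-,R)$ to the resolution thus gives $C^\bullet$. This proves the first assertion. Also $H^0=\operatorname{Hom}_S(R,R)=R$, which proves the second.

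A $1$-cocycle $(\varphi_i)\in\operatorname{Hom}_S(\mathcal S,R)^q$ defines an $S$-linear map
$$(y_1,\dots,y_q)\to R,\qquad \sum f_iy_i\mapsto\sum\varphi_i(f_i).$$
The inclusion $S\subset\mathcal S$ lifts the identity of $R$. So the class of the cocycle in $\operatorname{Ext}^1_S(R,R)=\operatorname{Hom}_S(I,R)$ is the restriction of this map to $I$.

By Taylor's formula, each $f\in I$ can be written as $\sum f_iy_i$ with $f_i\equiv\partial f/\partial x_i$ modulo $(y_1,\dots,y_q)$. If $\varphi_i$ corresponds to multiplication by $u_i\in R$, then $\varphi_i(f_i)=u_i\,\partial f/\partial x_i$. Hence $\iota_1$ is the map whose cokernel defines $T^1_t$. ∎

**Lemma 2.3.** *Suppose $q\ge2$. Each $\iota_p$ is injective with cokernel of finite length $h_p$, and*
$$\sum_{p=0}^q(-1)^ph_p=0.$$

*Proof.* The functions $\bar x_1,\dots,\bar x_q$ separate the finitely many geometric points of the étale $L$-algebra $K$. Since $k$ is infinite, a general $k$-linear combination of them also separates these points. After a linear change of the $x_i$, we may assume that $\bar x_1$ does.

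Put $Q=E/R$. This $P$-module is free, because $\varphi\mapsto\varphi(1)$ splits the inclusion $R\subset E$. Over an algebraic closure of $L$, the algebra $K$ becomes the algebra of diagonal matrices, and $\bar x_1$ has distinct eigenvalues. Thus $a_1$ is invertible on $Q\otimes_PL$. So $a_1$ is injective on $Q$, and $Q/a_1Q$ has finite length $\ell$.

The complex $C^\bullet/D^\bullet$ is the Koszul complex of $a_1,\dots,a_q$ on $Q$. Since $a_1$ is injective, it is quasi-isomorphic, up to a shift, to the Koszul complex of $a_2,\dots,a_q$ on $Q/a_1Q$. Its cohomology therefore has finite length, and its Euler characteristic is
$$\pm\,\ell\sum_{p}(-1)^p\binom{q-1}{p}=0 .$$

The modules $D^p$ are torsion-free, so the connecting maps $H^{p-1}(C^\bullet/D^\bullet)\to D^p$ vanish. The long exact sequence breaks into short exact sequences
$$0\to D^p\xrightarrow{\ \iota_p\ }H^p\to H^p(C^\bullet/D^\bullet)\to0 ,$$
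and the lemma follows. ∎

### 2.3 Duality

Let $\tau_p$ be the length of the torsion submodule of $H^p$. It is zero for $p<0$ and for $p>q$.

**Proposition 2.4.** *Suppose $q\geq2$. Then:*

1. *$h_0=0$, $h_1=\dim T^1_t$, $\tau_0=\tau_1=0$ and $\tau_2=\dim T^2_R$;*
2. *$\sum_p(-1)^ph_p=0$;*
3. *$\tau_p=\tau_{q+1-p}$ for all $p$;*
4. *$h_p+h_{q-p}=\binom qp\Delta+\tau_p+\tau_{q-p}$ for $0\le p\le q$.*

*Proof.* Assertion 1 follows from Lemmas 1.1 and 2.2. Assertion 2 is Lemma 2.3.

The form $\operatorname{tr}(\varphi\psi)$ on $E$ is perfect over $P$, and each $a_i$ is skew-adjoint for it. Identify $\bigwedge^q(P^q)$ with $P$. We obtain perfect pairings
$$C^p\times C^{q-p}\to P,\qquad\langle\alpha\otimes\varphi,\beta\otimes\psi\rangle=(\alpha\wedge\beta)\operatorname{tr}(\varphi\psi),$$
which satisfy $\langle d\xi,\zeta\rangle=\pm\langle\xi,d\zeta\rangle$. So $C^\bullet$ is isomorphic to its $P$-dual shifted by $q$.

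Since $P$ is a discrete valuation ring, the universal coefficient theorem gives exact sequences
$$0\to\operatorname{Ext}^1_P(H^{q+1-p},P)\to H^p\to\operatorname{Hom}_P(H^{q-p},P)\to0 .\tag{2}$$
The left term is the torsion of $H^p$, and its length is $\tau_{q+1-p}$. This proves assertion 3.

Let $\overline H{}^p$ be $H^p$ modulo torsion. By Lemma 2.3, we may regard $\overline H{}^p$ as a lattice in $\bigwedge^p(L^q)\otimes_L K$ containing $D^p$. Since $D^p$ meets the torsion of $H^p$ trivially,
$$[\overline H{}^p:D^p]=h_p-\tau_p .$$

On $D^p\times D^{q-p}$ the pairing is $(\alpha\wedge\beta)\operatorname{Tr}_{K/L}(uv)$. So the dual lattice of $D^{q-p}$ is $\bigwedge^p(P^q)\otimes_P R^\sharp$. By (2), the dual lattice of $\overline H{}^{q-p}$ is $\overline H{}^p$. Hence
$$D^p\subset\overline H{}^p\subset\textstyle\bigwedge^p(P^q)\otimes_P R^\sharp .$$
The first inclusion has index $h_p-\tau_p$. The second is dual to $D^{q-p}\subset\overline H{}^{q-p}$, so it has index $h_{q-p}-\tau_{q-p}$. The total index is $\binom qp\Delta$. This proves assertion 4. ∎

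## 3. Study of the case of embedding dimension four

In this section we prove the

**Theorem 3.1.** *If $R$ has embedding dimension at most $4$, then*
$$\dim T^1_R=e(R)+\tfrac12\dim T^2_R\ \ge\ \delta+m-r .$$
*In particular, $R$ is rigid only if it is regular.*

*Proof.* Write $R$ as a quotient of a power series ring in four variables. After a general linear change of coordinates, one of them is a projection. So we are in the setting of Section 2, with $q=3$.

We apply Proposition 2.4. Assertion 3 gives $\tau_3=\tau_1=0$. Assertion 4, for $p=0$ and $p=1$, gives
$$h_3=\Delta,\qquad h_2=3\Delta+\tau_2-h_1 .$$
Assertion 2 now reads
$$0=-h_1+h_2-h_3=-2h_1+2\Delta+\tau_2 .$$
Thus $\dim T^1_t-\Delta=\frac12\dim T^2_R$. Proposition 2.1 gives the formula, and Lemma 1.2 gives the inequality. Finally, $m\ge r$, and $\delta\ge1$ when $R$ is singular. ∎

**Remark 3.2.** For the four coordinate axes in $\mathbb C^4$, one has $\delta=3$ and $[\widetilde\Theta:\Theta]=4$, so $e(R)=5$. The classical values are $\dim T^1_R=8$ and $\dim T^2_R=6$, in agreement with the theorem.

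**Corollary 3.3.** *If $R$ has embedding dimension at most $4$, then $\dim T^2_R$ is even. If moreover $k=\mathbb C$ and $R$ is smoothable, then the base of its semiuniversal deformation is smooth if and only if $T^2_R=0$.*

*Proof.* The first assertion is immediate from Theorem 3.1. If $T^2_R=0$, the base is smooth. Conversely, if the base is smooth and $R$ is smoothable, then the base is a smoothing component. It has dimension $e(R)$ by [De, Théorème 2.27]. So $\dim T^1_R=e(R)$, and $T^2_R=0$. ∎

For a projection $f$, the number $\mu(f)=\Delta$ is the Milnor number of the function $f$, and $\tau(f)=\dim T^1_f$ is its Tjurina number. Mond and van Straten [MvS] proved Goryunov's conjecture that these agree on space curves.

**Corollary 3.4.** *If $R$ has embedding dimension at most $4$, then every projection $f$ satisfies*
$$\tau(f)=\mu(f)+\tfrac12\dim T^2_R .$$

*Proof.* Add $f$ to a set of generators of $R$. Proposition 2.1 holds for this presentation, and we combine it with Theorem 3.1. ∎

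**Corollary 3.5.** *Let $Z$ be a reduced projective curve in a smooth fourfold $X$, with normal sheaf $\mathcal N$. Then*
$$\chi(\mathcal N)=-K_X\cdot Z+\chi(\mathcal O_Z)+\tfrac12\sum_{z\in Z}\dim T^2_{\mathcal O_{Z,z}} .$$

*Proof.* Let $\widetilde Z$ be the normalization. Since $\chi(\Theta_{\widetilde Z})=3\chi(\mathcal O_{\widetilde Z})$, the definition of the Deligne number gives
$$\chi(\Theta_Z)=3\chi(\mathcal O_Z)+\sum_z e(\mathcal O_{Z,z}).$$
Riemann–Roch gives $\chi(T_X|_Z)=-K_X\cdot Z+4\chi(\mathcal O_Z)$. Now apply Theorem 3.1 to the last term of the exact sequence
$$0\to\Theta_Z\to T_X|_Z\to\mathcal N\to\mathcal T^1_Z\to0 .\qquad∎$$

## 4. Study of the Gorenstein case in embedding dimension five

In this section we prove the

**Theorem 4.1.** *There is a non-smoothable Gorenstein curve singularity of embedding dimension $5$, with $105$ smooth branches and $\delta=420$.*

We start from a graded Gorenstein curve, place it in a large family, and count moduli. Throughout, $B=k^{105}$ with componentwise multiplication.

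### 4.1 A graded Gorenstein curve

For $\ell=(\ell_1,\dots,\ell_5)\in B^5$, let $V_j(\ell)\subset B$ be the span of the monomials of degree $j$ in the $\ell_i$.

**Lemma 4.2.** *There exist $\ell\in B^5$ and a unit $\eta_0\in B$ such that*
$$\big(\dim V_j(\ell)\big)_{0\le j\le8}=(1,5,15,35,70,90,100,104,105),$$
*and such that the coordinates of $v\eta_0$ sum to zero for every $v\in V_7(\ell)$.*

*Proof.* Consider the boundary complex of the cyclic polytope of dimension $8$ with $12$ vertices. Its Stanley–Reisner ring is Gorenstein of dimension $8$, with $h$-vector
$$(1,4,10,20,35,20,10,4,1)$$
[BH, Chapter 5]. It defines a union of $105$ linear spaces of dimension $7$ in $\mathbb P^{11}$.

Let $G$ be its quotient by seven general linear forms. Then $G$ is Gorenstein of dimension one and generically reduced, hence reduced. It is the coordinate ring of $105$ points in $\mathbb P^4$. So
$$G=\bigoplus_j V_j(\ell)\,t^j\subset B[t]$$
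for some $\ell\in B^5$. The dimensions of the $V_j(\ell)$ are the partial sums of the $h$-vector.

We find $\delta(G)=\sum_{j\le7}(105-\dim V_j(\ell))=420$. Since $G$ is Gorenstein, its conductor has colength $840$ in $B[t]$. The conductor contains $t^8B[t]$, which has the same colength, so the two are equal.

The space $V_7(\ell)$ is a hyperplane of $B$. Let $\eta_0\in B$ define it. If a coordinate of $\eta_0$ were zero, the corresponding idempotent $b$ would lie in $V_7(\ell)$, and $bt^7$ would lie in the conductor. So $\eta_0$ is a unit. ∎

### 4.2 Construction of a family

Put $\mathcal B=B[t]/(t^8)$, which has dimension $840$. For $\eta,u\in\mathcal B$, let $\lambda_\eta(u)$ be the sum of the coordinates of the coefficient of $t^7$ in $u\eta$. This is the sum of the residues of $u\eta\,t^{-8}dt$ on the $105$ branches. If $\eta$ is a unit, the bilinear form $\lambda_\eta(uv)$ on $\mathcal B$ is nondegenerate.

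For $x=(x_1,\dots,x_5)\in(t\mathcal B)^5$, let $A_x\subset\mathcal B$ be the $k$-subalgebra generated by the $x_i$. Let $R_x\subset B[[t]]$ be the inverse image of $A_x$. Let $\ell(x)\in B^5$ be the vector of coefficients of $t$ in $x$.

Define $Y\subset(t\mathcal B)^5\times\mathcal B$ to be the set of pairs $(x,\eta)$ satisfying:

- the equations $\lambda_\eta(x^\alpha)=0$, for all monomials $x^\alpha$ of degree at most $7$;
- the open conditions that $\eta$ is a unit, $\dim A_x\ge420$, $\dim V_1(\ell(x))=5$ and $V_8(\ell(x))=B$.

By Lemma 4.2, $Y$ contains $(t\ell,\eta_0)$. The ambient space has dimension $5\cdot735+840=4515$, and there are $\binom{12}{5}=792$ equations. So an irreducible component $Y_0$ of $Y$, taken with its reduced structure, satisfies
$$\dim Y_0\ge 4515-792=3723.\tag{3}$$

**Lemma 4.3.** *For $(x,\eta)\in Y$, one has $\dim A_x=420$. The ring $R_x$ is a Gorenstein curve singularity of embedding dimension $5$, with $105$ smooth branches and $\delta=420$.*

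*Proof.* Monomials of degree at least $8$ vanish in $\mathcal B$, so $\lambda_\eta$ vanishes on the algebra $A_x$. Thus $A_x$ is totally isotropic for a nondegenerate form on a space of dimension $840$. Hence $\dim A_x=420$, and $\delta(R_x)=420$.

Since $V_8(\ell(x))=B$, the $\ell_i(x)$ have no common zero. So all branches are smooth, and $V_1(\ell(x))$ contains a unit of $B$. It follows that $V_j(\ell(x))=B$ for all $j\ge8$. The closed subalgebra generated by lifts of the $x_i$ therefore contains $t^8B[[t]]$, and so equals $R_x$. The linear terms of the $x_i$ are independent, so the embedding dimension is $5$.

Let $\omega$ be the dualizing module of $R_x$. It consists of the meromorphic forms $\theta$ such that the residues of $f\theta$ sum to zero for every $f\in R_x$, and it contains $B[[t]]\,dt$ with colength $\delta$ [Se1, IV.9].

Lift $\eta$ to $B[[t]]$ and put $\theta=\eta\,t^{-8}dt$. Then $\theta\in\omega$. The submodule $R_x\theta$ contains $B[[t]]\,dt$ with colength $\dim A_x=420$. So $\omega=R_x\theta$, and $R_x$ is Gorenstein. ∎

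### 4.3 Counting moduli

Let $\Pi$ be the variety of triples $\pi=(x,\eta,p)$, where $(x,\eta)\in Y_0$ and $p=(p_1,\dots,p_{105})$ consists of distinct points of $\mathbb A^1\subset\mathbb P^1$. By (3),
$$\dim\Pi\ge3828 .$$

Let $z$ be the coordinate on $\mathbb A^1$, and use $t=z-p_j$ as a parameter at $p_j$. Define a curve $Z_\pi$ by gluing the points $p_j$ together, keeping the functions whose $7$-jets at these points form an element of $A_x$.

The curve $Z_\pi$ is integral and projective, with normalization $\mathbb P^1$. It has one singular point, with completed local ring $R_x$. Its arithmetic genus is $g=420$. The algebras $A_x$ form a vector subbundle of $Y_0\times\mathcal B$, so the $Z_\pi$ form a flat family over $\Pi$.

*Proof of Theorem 4.1.* Suppose that $R_x$ is smoothable for every $(x,\eta)\in Y_0$. A reduced projective curve with smoothable singularities is smoothable [Ha, §29]. So every $Z_\pi$ is smoothable.

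Fix $d$ so large that every line bundle of degree $d$ on every $Z_\pi$ is very ample and has no $H^1$. Put $N=d-g+1$. Let $\Pi'$ parametrize a point $\pi\in\Pi$, a line bundle of degree $d$ on $Z_\pi$, and a basis of its sections up to a scalar. Then
$$\dim\Pi'=\dim\Pi+g+N^2-1 .$$
There is a natural morphism $\Phi$ from $\Pi'$ to the Hilbert scheme of $\mathbb P^{N-1}$.

The line bundle and its sections extend to any smoothing of $Z_\pi$. So the image of $\Phi$ lies in the closure of the locus of smooth curves of genus $g$ embedded by complete linear systems of degree $d$. This locus has dimension
$$(3g-3)+g+N^2-1 .$$

We now bound the fibres of $\Phi$. Fix an embedded curve $Z$ in its image. A point of the fibre gives an isomorphism $Z_\pi\cong Z$, which determines the line bundle and the basis. This isomorphism lifts to an isomorphism of $\mathbb P^1$ with the normalization of $Z$, and there is a $3$-dimensional family of those.

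Such a lift determines the points $p_j$ up to their order. Once they are ordered, it determines the algebra $A=A_x$. The remaining choices are:

- five elements $x_i$ of the maximal ideal of $A$, which give at most $5\cdot419=2095$ parameters;
- an element $\eta$ with $\lambda_\eta(A)=0$, which gives at most $840-420=420$ parameters.

Every fibre of $\Phi$ thus has dimension at most $3+2095+420=2518$. Comparing dimensions, we obtain
$$1310=3828-2518\le\dim\Pi-2518\le 3g-3=1257,$$
which is absurd. So some $R_x$ is not smoothable, and Lemma 4.3 completes the proof. ∎

## Open questions

Theorem A leaves the rigidity conjecture open from embedding dimension $5$ on. For $q=4$, assertion 2 of Proposition 2.4 is a formal consequence of assertions 3 and 4, so our argument says nothing about $h_1$. Theorem B shows that smoothing cannot settle even the Gorenstein case there.

**Question 1.** *Is there a rigid singular reduced curve of embedding dimension $5$? Is there a Gorenstein one?*

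Theorem A produces nontrivial first-order deformations. We do not know whether some of them always extend to one-parameter families.

**Question 2.** *For a curve singularity of embedding dimension $4$, does every component of the base of the semiuniversal deformation have dimension at least $e(R)$?*

We have not tried to minimize the invariants in Theorem B.

**Question 3.** *What is the smallest multiplicity of a non-smoothable Gorenstein curve singularity in $\mathbb C^5$?*

## Abstract

We prove that no singular reduced curve of embedding dimension at most four is rigid. For such a curve, the dimension of $T^1$ is the Deligne number plus half the dimension of $T^2$. This establishes the rigidity conjecture for curves in the first embedding dimension where non-smoothable curves occur. We also show that non-smoothable Gorenstein curve singularities exist in embedding dimension five, the smallest possible over $\mathbb C$.

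**Keywords.** Curve singularity, rigidity, smoothability, Deligne number, commuting matrices, Gorenstein ring.

**Mathematics Subject Classification.** 14B07, 14H20, 13D10, 13H10.
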